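# Quantum $\mathcal D$-modules of complete intersection fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety fibred over a smooth base $B$ in Fano complete intersections of index $r$, with arbitrary singular fibres. We prove that every atom of the quantum $\mathcal D$-module of $B$ occurs in that of $X$ with at least $r$ times its multiplicity. We also determine the Stokes filtration of the fibrewise quantum connection on the whole cohomology of $X$. It is rational for the $\widehat\Gamma$-structure and comes from a semiorthogonal decomposition. No positivity along the base is needed, so the results cover all conic bundles and quadric fibrations with smooth total space and base. As an application, no rational fourfold is fibred in rational curves over a very general cubic threefold.

*Mathematics Subject Classification.* 14N35, 14J33, 14E08, 14F08, 34M40.

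# 1 Introduction

This paper describes the quantum $\mathcal D$-module of a variety fibred in Fano complete intersections. For a single nef complete intersection in a toric manifold, Reichelt and Sevenheck [RS17] recovered the ambient quantum $\mathcal D$-module from a Landau-Ginzburg model and placed it in a non-commutative Hodge structure. The conjectures of [KKP08, Iri09, GGI16, SS20] ask for more. The quantum $\mathcal D$-module should decompose as the derived category does, and its Stokes structure should be the rational structure cut out by that decomposition. For a uniruled variety, the basic test is a Mori fibration.

Decomposition theorems are known for projective bundles [IK23], blow-ups [Iri23] and certain variations of GIT quotients [GYY25]. Their proofs use a smooth variety with a torus action that has the base, or the centre, as a fixed component. Already for a conic bundle, the natural candidate is a family of cones, singular along the base. The usual quantum Lefschetz theorem does not apply either, since the defining bundle need not be convex on horizontal curves. On the Stokes side, the closest results are those of Sanda and Shamoto [SS20] for a single Fano complete intersection, and of Shen and Shoemaker [ShS25] for the extremal quantum connection of a standard flip.

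Our decomposition theorem comes from a congruence, and its proof computes no horizontal Gromov-Witten invariant. We construct a sequence of varieties whose quantum $\mathcal D$-modules consist of one copy of that of $X$ and many copies of that of $B$. The Landau-Ginzburg model of the fibre shows that almost all of their spectrum lies in one very long Galois orbit. This orbit is longer than the number of known copies of $B$ by exactly $r$, and only $X$ can make up the difference.

The rest of the introduction states the results, with conic bundles as a running example.

## 1.1 Complete intersection fibrations

Let $B$ be a connected smooth complex projective variety, and put $b=\dim H^*(B)$. Cohomology has complex coefficients and includes the odd part. Let $V$ be a vector bundle of rank $N$ on $B$, let $\pi:\mathbb P=\mathbb P(V)\to B$ be its bundle of lines, and put $h=c_1(\mathcal O(1))$. Consider a bundle
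$$E=\bigoplus_{d\ge1}\mathcal O(d)\otimes\pi^*L_d$$
of rank $c\geq1$, where the $L_d$ are vector bundles on $B$. We list the degrees with multiplicity as $d_1,\dots,d_c$.

**Definition 1.1.** A *complete intersection fibration of index $r$* is the projection $f:X\to B$ from the zero locus $i:X\hookrightarrow\mathbb P$ of a transverse section of $E$, where
$$r=N-\sum_j d_j\ge1 .$$

Thus $X$ is smooth, but $f$ need not be smooth or even flat. The Koszul resolution gives
$$Rf_*\mathcal O_X=\mathcal O_B,\qquad Rf_*\mathcal O_X(-j)=0\quad(0<j<r).\tag{1}$$
Hence any $r$ consecutive subcategories $f^*D^b(B)\otimes\mathcal O(k)$ are semiorthogonal. Their complement $\mathcal K$ is the Kuznetsov component.

A flat conic bundle with smooth total space is the case $N=3$, $c=1$, $d_1=2$, $r=1$. For conic bundles, and for all flat quadric fibrations, $\mathcal K$ is the derived category of the even Clifford algebra [Kuz08].

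## 1.2 Decomposition of the quantum $\mathcal D$-module

At a general point, the big quantum $\mathcal D$-module of a smooth projective variety $Z$ splits according to the eigenvalues of the Euler field. Katzarkov, Kontsevich, Pantev and Yu [KKPY25] call the equivalence classes of the summands *Hodge atoms*. We write
$$[Z]=\sum_\gamma m_\gamma(Z)\,\gamma$$
for the resulting formal sum. The definition, recalled in subsection 2.2, needs no convergence hypothesis.

**Theorem 1.2** (see Theorem 3.4). *For a complete intersection fibration of index $r$,*
$$[X]=r\,[B]+R,$$
*where $R$ is a sum of atoms with non-negative multiplicities.*

For a conic bundle, the $m$-th auxiliary variety has class $m(m+3)[B]+[X]$, while the Galois orbit has length $m(m+3)+1$. This case has a birational consequence.

**Corollary 1.3** (see Corollary 3.5). *No rational fourfold admits a dominant rational map to a very general cubic threefold whose general fibre is an irreducible rational curve.*

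## 1.3 Stokes structures

Keeping only the curves contracted by $f$ gives the *vertical* quantum product $\circ$ on $H^*(X)$. It is a finite sum, so we may set its Novikov variables equal to $1$. Put
$$D=\prod_j d_j^{d_j},\qquad T=rD^{1/r},\qquad \theta_k=-\frac{2\pi k}{r},\qquad
\varepsilon=\begin{cases}\prod_j d_j!&r=1,\\0&r>1.\end{cases}$$

**Theorem 1.4** (see Theorem 4.3 and Corollary 4.4).

1. *The operator $c_1(X)\circ$ has the eigenvalues $u_k=Te^{\sqrt{-1}\theta_k}-\varepsilon$, for $0\le k<r$, each with multiplicity $b$. Its only other possible eigenvalue is $-\varepsilon$.*
2. *In every direction, the filtration of flat sections by exponential growth rate is defined over the $\widehat\Gamma$-rational structure. In a general direction, its graded pieces are the complexified topological $K$-groups of $r$ consecutive categories $f^*D^b(B)\otimes\mathcal O(k)$ and of $\mathcal K$.*
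3. *If the small quantum product of $X$ converges, this filtration persists for the full quantum connection when the base is sufficiently large.*

For a conic bundle the eigenvalues are $2$ and $-2$. The first carries $K(B)$, and the second carries the $K$-theory of the Clifford algebra.

## 1.4 Scope of the results

These results fall short of the general conjectures. We do not treat arbitrary Fano fibres, and we prove no purity or polarization statement for the residual part. Theorem 1.2 compares multiplicities. We expect the $r$ copies of $[B]$ to be the atoms lying over the eigenvalues $u_k$, but our proof does not locate them.

# 2 Vertical quantum cohomology and atoms

This section collects the facts about vertical Gromov-Witten invariants that we need. We then show that a large irreducible factor in the vertical spectrum imposes a congruence on the atoms of the full quantum $\mathcal D$-module.

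## 2.1 Preliminaries

Let $g:Z\to B$ be a morphism of smooth projective varieties such that $-K_Z$ is $g$-ample. An effective curve class $\beta$ is *vertical* if $g_*\beta=0$. The vertical product is
$$x\circ x'=\sum_{\beta\text{ vertical}}q^\beta\,(\mathrm{ev}_3)_*\big(\mathrm{ev}_1^*x\cdot\mathrm{ev}_2^*x'\cap[\overline{\mathcal M}_{0,3}(Z,\beta)]^{\rm vir}\big).$$
It is associative and $H^*(B)$-linear. The sum is finite for degree reasons.

In our applications there is a principal $G$-bundle on $B$, with $G$ a product of general linear groups. It acts on a smooth projective toric variety $Y_0$ and on a globally generated vector bundle $\mathcal E_0$ over $Y_0$. Let $Y\to B$ and $\mathcal E$ be the associated bundles, and let $i:Z\hookrightarrow Y$ be the zero locus of a transverse section of $\mathcal E$.

For vertical $\beta$, let $\mathcal E_{0,l,\beta}$ be the vector bundle of sections of $\mathcal E$ along a stable map. Evaluation at the last marked point gives
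$$0\to\mathcal E_{0,l,\beta}(l)\to\mathcal E_{0,l,\beta}\to\mathrm{ev}_l^*\mathcal E\to0.\tag{2}$$
Inserting $c_{\rm top}(\mathcal E_{0,3,\beta}(3))$ defines the vertical twisted product $\bullet$ on $H^*(Y)$, as in [RS17, section 4.1].

**Lemma 2.1.**

1. *The ring $(H^*(Y),\bullet)$ is obtained from the $G$-equivariant twisted quantum ring of $(Y_0,\mathcal E_0)$ by the base change $H_G^*(\mathrm{pt})\to H^*(B)$.*
2. *The map $i^*:(H^*(Y),\bullet)\to(H^*(Z),\circ)$ is a ring homomorphism, when Novikov variables on $Z$ are specialized to those of $Y$.*

*Proof.* A vertical stable map lies in one fibre, and the pull-back of $T_B$ to it has no $H^1$. The moduli space, its obstruction theory and the bundles in (2) are therefore associated with those of $Y_0$. This proves 1.

By [KKP03], the sum of the virtual classes for $Z$ lying over $\beta$ is the localized Euler class of $\mathcal E_{0,3,\beta}$, applied to the virtual class for $Y$. By (2), we can compute it in two steps. First apply the refined Gysin map $i^!$ along $\mathrm{ev}_3$, and then apply the localized Euler class of $\mathcal E_{0,3,\beta}(3)$. Since $i^!$ commutes with push-forward along $\mathrm{ev}_3$, we obtain 2. $\square$

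## 2.2 Atoms and congruences

We recall the construction of [KKPY25, sections 3–5]. Let $\Bbbk$ be algebraically closed of characteristic zero. Let $\mathbb K=\Bbbk(\!(y^{\mathbb Q})\!)$ be the non-archimedean coefficient field, with $\Bbbk$ trivially valued and $|y|<1$.

The big quantum product of $Z$ defines an analytic family of products on $H^*(Z)$, over a smooth connected $\mathbb K$-analytic space $\mathcal B_Z$. The coordinates of $\mathcal B_Z$ are the Novikov parameters, whose valuation ranges over the ample cone, and parameters for the remaining Hodge classes. Where the latter vanish, the Euler operator is small quantum multiplication by $c_1(Z)$.

Let $U_Z\subset\mathcal B_Z$ be the locus where the Euler operator has the largest number of distinct eigenvalues. Its complement is a proper closed analytic subset. Over $U_Z$ the eigenvalues form a finite étale cover.

A *local atom* is a connected component of this cover. Its *multiplicity* is its degree over $U_Z$. Its *rank* is the dimension of the corresponding generalized eigenspace. An *atom* is a class of local atoms under the identifications supplied by isomorphisms, disjoint unions, blow-ups and projective bundles. The integer $m_\gamma(Z)$ is the sum of the multiplicities of the local atoms in the class $\gamma$.

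**Theorem 2.2** ([KKPY25], based on [Iri23, IK23]).

1. *For a vector bundle $W$ on $Z$, and a smooth subvariety $C\subset Z$ of codimension $d\ge2$,*
$$[\mathbb P(W)]=(\operatorname{rk}W)[Z],\qquad[\mathrm{Bl}_CZ]=[Z]+(d-1)[C].$$
2. *The generalized eigenspace of a local atom is a representation of the Hodge group, that is, of the Tannakian group of polarizable Hodge structures modulo Tate twists. Its isomorphism class, and hence its rank, depends only on the atom.*
3. *If $Z$ is connected and $K_Z$ is nef, then $[Z]$ is a single atom, with representation $H^*(Z)$.*

The next lemma passes from vertical invariants to atoms.

**Lemma 2.3.** *Let $g:Z\to B$ have relatively ample anticanonical class. Choose integral divisor classes $D_1,\dots,D_p$, and specialize $q^\beta=\prod_jq_j^{D_j\cdot\beta}$. Suppose that*
$$\det\big(\lambda-c_1(Z)\circ\big)=\Pi^{\,l}\,C$$
*in $\Bbbk[q_1^{\pm1},\dots,q_p^{\pm1}][\lambda]$, where $\Pi$ is monic and irreducible of degree $n$, and $\deg C=e$. Then for every atom $\gamma$ there is an integer $e_\gamma$ with*
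$$m_\gamma(Z)\equiv e_\gamma\pmod n,\qquad0\le e_\gamma\le e .$$

*Proof.* For a local atom $\alpha$, let $p_\alpha$ be the monic polynomial on $U_Z$ whose roots are the eigenvalues belonging to $\alpha$. Its degree is the multiplicity of $\alpha$. Its coefficients are locally bounded on $\mathcal B_Z$, so they extend to $\mathcal B_Z$ by the Riemann extension theorem [Lüt74]. The characteristic polynomial of the Euler operator is
$$\prod_\alpha p_\alpha^{\operatorname{rk}\alpha}.\tag{3}$$

Choose an ample class $\eta$ on $B$ such that $\omega=c_1(Z)+g^*\eta$ is ample. Map the affinoid torus $|q_1|=\dots=|q_p|=1$ to $\mathcal B_Z$ by giving $\beta$ the weight $y^{\omega\cdot\beta}q^\beta$ and setting all other parameters to zero. The Euler operator becomes
$$\sum_\beta y^{\omega\cdot\beta}q^\beta C_\beta,$$
where $C_\beta$ is a rational matrix which raises complex cohomological degree by $1-c_1(Z)\cdot\beta$. Conjugating by $y^{\deg/2}$ and dividing by $y$ gives
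$$\sum_\beta y^{\eta\cdot g_*\beta}q^\beta C_\beta.\tag{4}$$

If $C_\beta\ne0$, then $c_1(Z)\cdot\beta$ is bounded. As $\omega$ is ample, each power of $y$ in (4) receives only finitely many terms. Thus (4) has entries of norm at most one, and its reduction is $c_1(Z)\circ$.

Rescale $\lambda$ by $y$ accordingly. The roots of each $p_\alpha$ now have norm at most one at every point of the torus, and hence so do its coefficients. We may therefore reduce the factorization (3). Write
$$\overline p_\alpha=\Pi^{a_\alpha}C_\alpha,\qquad\Pi\nmid C_\alpha .$$
Unique factorization gives $\sum_\alpha\deg C_\alpha\le e$. The multiplicity of $\alpha$ is $na_\alpha+\deg C_\alpha$. It remains to put $e_\gamma=\sum_{\alpha\in\gamma}\deg C_\alpha$. $\square$

# 3 Cayley hypersurfaces and the decomposition theorem

We now construct varieties to which Lemma 2.3 applies with $n$ arbitrarily large and $e$ fixed. They are obtained by the Cayley trick after adding linear equations. Kiem, Kim, Lee and Lee [KKLL17] used this device to embed derived categories of complete intersections into those of Fano varieties.

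## 3.1 The auxiliary varieties

Let $m\ge2$, and put
$$\mathbb P_m=\mathbb P(V\oplus\mathcal O_B^m),\qquad E_m=\bigoplus_d\mathcal O(d)\otimes L_d\ \oplus\ \mathcal O(1)^m,$$
$$N_m=N+m,\qquad c_m=c+m.$$
The equations of $X$ and the $m$ new coordinates form a transverse section $s_m$ of $E_m$, again with zero locus $X$. We extend the list of degrees by $d_{c+1}=\dots=d_{c_m}=1$. Then $N_m-\sum_{j\le c_m}d_j=r$.

Let $Y=\mathbb P(E_m^\vee)$ and $\xi=c_1(\mathcal O_Y(1))$. The section $s_m$ defines a divisor $Z_m\subset Y$ of class $\xi$. Finally, put
$$n=(c_m-1)N_m+r .$$

**Lemma 3.1.** *The variety $Z_m$ is smooth, its anticanonical class is ample over $B$, and*
$$[Z_m]=(n-r)[B]+[X].\tag{5}$$

*Proof.* Away from $X$, the map $Z_m\to\mathbb P_m$ is a $\mathbb P^{c_m-2}$-bundle. Near a point of $X$, the components $x_j$ of $s_m$ are part of a coordinate system, and $Z_m$ has the equation $\sum x_jw_j=0$, with $[w]\in\mathbb P^{c_m-1}$. This proves smoothness.

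The subvariety $\mathbb P(E_m^\vee|_X)$ has codimension $c_m-1$ in $Z_m$. In the local model, its blow-up consists of the triples $(x,\ell,[w])$, where $\ell$ is a line containing $x$ and annihilated by $w$. So this blow-up is the projectivization of a bundle of rank $c_m-1$ on $\mathrm{Bl}_X\mathbb P_m$. Theorem 2.2 gives
$$[Z_m]+(c_m-2)c_m[X]=(c_m-1)\big(N_m[B]+(c_m-1)[X]\big),$$
which is (5).

By adjunction,
$$c_1(Z_m)\equiv rh+(c_m-1)\xi\pmod{H^2(B)}.$$
On the fibres of $Y\to B$, the class $h$ is nef and $\xi$ is ample, because all $d_j$ are positive. $\square$

## 3.2 The spectrum of the fibre

The fibre $Y_0$ of $Y\to B$ is toric. Its invariant divisors have class $h$, occurring $N_m$ times, and the classes $\xi-d_jh$. Its nef cone is spanned by $h$ and $\xi-h$. We write $q^\beta=q_1^{h\cdot\beta}q_2^{\xi\cdot\beta}$ and $\Lambda=rh+(c_m-1)\xi$. In this subsection, products over $j$ run from $1$ to $c_m$.

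**Lemma 3.2.** *In the twisted quantum ring of $(Y_0,\mathcal O(\xi))$, the characteristic polynomial $\chi_0$ of $\Lambda\bullet$ has a monic irreducible factor $\Pi\in\Bbbk[q_1^{\pm1},q_2^{\pm1}][\lambda]$ of degree $n$.*

*Proof.* Every non-zero effective class satisfies $\Lambda\cdot\beta\ge c_m-1\ge2$. The mirror map in Givental's theorem [Giv98] is therefore trivial. Setting $z=0$ in the hypergeometric operators of the two extremal classes (see [RS17, Theorem 6.9]) gives the relations
$$\prod_j(\xi-d_jh)=q_2\xi,\qquad h^{N_m}=q_1q_2\,\xi\prod_j(\xi-d_jh)^{d_j-1}.\tag{6}$$

The Novikov ring $\Bbbk[q_2,q_1q_2]$ is positively graded, and modulo its maximal ideal the relations (6) present $H^*(Y_0)$. By the graded Nakayama lemma, the algebra defined by (6) is generated as a module by $N_mc_m$ elements and surjects onto the twisted quantum ring. The latter is free of this rank, so (6) is a presentation.

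Now regard $h$ and $\xi$ as independent variables. The formulas
$$q_1=\frac{h^{N_m}}{\prod_j(\xi-d_jh)^{d_j}},\qquad q_2=\frac{\prod_j(\xi-d_jh)}{\xi}\tag{7}$$
solve (6), so they define a homomorphism from the twisted ring to $\Bbbk(h,\xi)$. They parametrize the critical locus of the affine Landau-Ginzburg model of $(Y_0,\mathcal O(\xi))$.

We compute the degree of the map (7). With $w=h/\xi$,
$$q_1=\xi^r\frac{w^{N_m}}{\prod_j(1-d_jw)^{d_j}},\qquad q_2=\xi^{c_m-1}\prod_j(1-d_jw).$$
Put $\delta=\gcd(r,c_m-1)$. The monomial $q_1^{(c_m-1)/\delta}q_2^{-r/\delta}$ depends only on $w$. Its numerator has degree $(n-r)/\delta$. Its denominator is prime to the numerator and has degree
$$\frac{(c_m-1)(N_m-r)+rc_m}{\delta}=\frac n\delta .$$
For general $q$ there are thus $n/\delta$ values of $w$, and each gives $\delta$ values of $\xi$. Hence $[\Bbbk(h,\xi):\Bbbk(q_1,q_2)]=n$.

Logarithmic differentiation of (7) gives
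$$h\,d\log q_1+\xi\,d\log q_2=N_m\,dh+\sum_jd(\xi-d_jh)-d\xi=d\Lambda .$$
Thus $h=q_1\partial_{q_1}\Lambda$ and $\xi=q_2\partial_{q_2}\Lambda$. In characteristic zero, these derivatives lie in $\Bbbk(q_1,q_2,\Lambda)$. So $\Lambda$ generates the extension, and its minimal polynomial $\Pi$ has degree $n$. It divides $\chi_0$, and its coefficients are Laurent polynomials by Gauß' lemma. $\square$

**Proposition 3.3.** *For all sufficiently large $m$,*
$$\det\big(\lambda-c_1(Z_m)\circ\big)=\Pi^bC,\qquad\deg C=e:=\dim H^*(X)-rb .$$

*Proof.* Let $\iota:Z_m\hookrightarrow Y$ be the inclusion, and write $c_1(Z_m)=\iota^*(\Lambda+\kappa)$ with $\kappa\in H^2(B)$. Filter $H^*(Y)$ by the ideals $H^{\ge j}(B)\cdot H^*(Y)$. By Lemma 2.1 and the Leray-Hirsch theorem, $(\Lambda+\kappa)\bullet$ has characteristic polynomial $\chi_0^b$.

The subspace $\ker\iota^*$ is invariant under this operator and is killed by cup product with $\xi$. On $H^*(Y_0)$, the cokernel of this cup product is $\mathbb C[h]/(h^{c_m})$. Its kernel therefore has dimension $c_m$, and the filtration gives
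$$\dim\ker\iota^*\le bc_m .$$
For large $m$ this is less than $n$. The characteristic polynomial on $\ker\iota^*$ is then prime to $\Pi$. Hence $\Pi^b$ divides the characteristic polynomial on $\operatorname{im}\iota^*$, and so also the one on $H^*(Z_m)$.

Taking ranks in (5) gives $\dim H^*(Z_m)=nb+e$. $\square$

## 3.3 The decomposition theorem

**Theorem 3.4.** *For a complete intersection fibration of index $r$ and every atom $\gamma$,*
$$m_\gamma(X)\ge r\,m_\gamma(B).$$

*Proof.* Put $\Delta_\gamma=m_\gamma(X)-r\,m_\gamma(B)$. By (5),
$$m_\gamma(Z_m)=n\,m_\gamma(B)+\Delta_\gamma .$$
Lemma 2.3 and Proposition 3.3 show that $\Delta_\gamma$ is congruent modulo $n$ to an integer in $[0,e]$. Neither $\Delta_\gamma$ nor $e$ depends on $m$, whereas $n\to\infty$ as $m\to\infty$. Taking $n>e+|\Delta_\gamma|$ forces $\Delta_\gamma\in[0,e]$. $\square$

In particular, if the Euler operator of $X$ has generically simple spectrum, so does that of $B$. Indeed, this property says that all atoms have rank one.

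The next argument uses the irrationality criterion of [KKPY25]. The new input is that the atoms of the base survive in every conic bundle over it.

**Corollary 3.5.** *Let $B_0$ be a very general cubic threefold. A fourfold with a dominant rational map to $B_0$, whose general fibre is an irreducible rational curve, is not rational.*

*Proof.* For the small quantum product of $B_0$, the generalized kernel of $c_1$ consists of $H^3(B_0)$ and a two-dimensional even part. This is Theorem 4.3 with $B$ a point, $N=5$ and $d_1=3$. The Hodge structure $H^3(B_0)$ is absolutely irreducible, because the monodromy group is Zariski dense in the symplectic group [Bea86]. Moving to a nearby point of $U_{B_0}$, we obtain an atom $\gamma$ with odd part $H^3(B_0)$ and even part of dimension at most two.

We claim that $\gamma$ occurs in no variety of dimension at most two. By Theorem 2.2 and the classification of surfaces, every atom of such a variety is the whole cohomology of a point, a curve of positive genus, or a surface with nef canonical class. A point has no odd cohomology. A surface has even cohomology of dimension at least three. In the case of a curve, the intermediate Jacobian of $B_0$ would be isogenous to a Jacobian, which is false for very general $B_0$ [dGFS24].

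By weak factorization [AKMW02] and Theorem 2.2, the atom $\gamma$ occurs in every smooth projective threefold birational to $B_0$. For the same reason, it occurs in no smooth projective rational fourfold.

By Sarkisov's theorem [Sar82], the given fibration is birational to a flat conic bundle $X\to B$ with $X$ and $B$ smooth and projective. Theorem 3.4 gives $m_\gamma(X)\ge m_\gamma(B)>0$. Hence $X$ is not rational. $\square$

# 4 Hypergeometric solutions and Stokes filtrations

We return to $f:X\to B$ and give a vertical class $\beta$ the weight $q^{h\cdot\beta}$, with $q=e^t$. The decaying flat sections will be expressed by Mellin-Barnes integrals, as in [GGI16, ShS25]. A geometric argument then controls the non-ambient cohomology, including the classes created by singular fibres. This section is independent of section 3.

## 4.1 Flat sections

Let $L(t,z)$ be the unique solution of
$$z\partial_tL=-(h\circ)L,\qquad L\,e^{th/z}=1+O(q).$$
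It converges for all $t$ and all $z\ne0$, since the equation has polynomial coefficients in $q$ and nilpotent residue. Put $\mu=(\deg-\dim X)/2$. At $t=0$, the flat sections of
$$z\partial_z-z^{-1}c_1(X)\circ+\,\mu$$
are the sections
$$s(x)=L(0,z)\,z^{-\mu}z^{c_1(X)}\,\widehat\Gamma_X\,(2\pi\sqrt{-1})^{\deg/2}x,\qquad x\in H^*(X).$$
The $\widehat\Gamma$-rational structure consists of those with $x\in H^*(X,\mathbb Q)$; see [Iri09, GGI16].

The unitarity of $L$ and the reflection formula for $\Gamma$ give
$$\big(s(x)(e^{-\pi\sqrt{-1}}z),\,s(x')(z)\big)=(2\pi)^{\dim X}\chi(x,x'),\tag{8}$$
where
$$\chi(x,x')=\int_X\big(e^{\pi\sqrt{-1}\deg/2}x\big)\,x'\operatorname{td}(X).$$
On Chern characters of vector bundles, $\chi$ is the Euler form.

Put $A_k=e^{kh}f^*H^*(B)$. By (1) and Grothendieck-Riemann-Roch, $\chi$ is non-degenerate on $A_k$, and $\chi(A_l,A_k)=0$ for $0<l-k<r$. Thus any $r$ consecutive spaces $A_k$ are linearly independent, and each has dimension $b$.

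For $\theta\in\mathbb R$, define
$$\nu_\theta(x)=-\limsup_{z\to0,\ \arg z=\theta}|z|\log\big\|e^{-\varepsilon/z}s(x)(z)\big\|,
\qquad\mathcal L^\theta_a=\{x:\nu_\theta(x)\ge a\}.$$
The factor $e^{-\varepsilon/z}$ moves the eigenvalue $-\varepsilon$ to zero.

In the variable $1/|z|$, our equation has asymptotically constant coefficients. Perron's theorem [Cop65, chapter IV] therefore gives
$$\dim\mathcal L^\theta_a=\#\big\{u:\operatorname{Re}\big((u+\varepsilon)e^{-\sqrt{-1}\theta}\big)\ge a\big\},\tag{9}$$
where $u$ runs over the eigenvalues of $c_1(X)\circ$, counted with multiplicity.

We shall compute in the equivariant ring
$$\mathcal H=\mathbb C[v_1,\dots,v_N,\ell_1,\dots,\ell_c][h]\Big/\prod_i(h+v_i).$$
It carries the Euler class $\mathbf e=\prod_j(d_jh+\ell_j)$ and the pairing $(x,x')^{\rm tw}=\pi_*(xx'\mathbf e)$. Define $L^{\rm tw}$ as above, using $\bullet$. Givental's equivariant mirror theorem [Giv96] states that
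$$J:=(L^{\rm tw})^{-1}1=e^{(th-\varepsilon q)/z}\sum_{l\ge0}q^l\,
\frac{\prod_j\prod_{a=1}^{d_jl}(d_jh+\ell_j+az)}{\prod_i\prod_{a=1}^l(h+v_i+az)}.\tag{10}$$

At $v=\ell=0$ and $q=1$, the hypergeometric equation of (10) gives the presentation
$$(h+\varepsilon)^N=D\,(h+\varepsilon)^{N-r}\tag{11}$$
of the twisted ring. In that ring, $rh\bullet$ has the simple eigenvalues $u_0,\dots,u_{r-1}$, and its remaining eigenvalue is $-\varepsilon$.

**Proposition 4.1.** *If $x\in A_k$ and $|\theta-\theta_k|<\pi/2$, then*
$$\nu_\theta(x)\ge T\cos(\theta-\theta_k).$$

*Proof.* Put $\mathcal H_p=\mathcal H/(v,\ell)^p$, and consider the $\mathcal H_p$-valued function
$$\sigma_k=L^{\rm tw}(t,z)\,z^{-\deg/2}z^{rh}\left(e^{2\pi\sqrt{-1}kh}\,\frac{\prod_i\Gamma(1+h+v_i)}{\prod_j\Gamma(1+d_jh+\ell_j)}\right).$$
By the splitting principle, we may substitute the Chern roots of $V$ and of the $L_d$ for $v$ and $\ell$. Lemma 2.1 and the uniqueness of $L$ give $i^*L^{\rm tw}=L\,i^*$.

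Consequently, for $x\in A_k$, the section $s(x)$ is the restriction of $\sigma_k|_{t=0}$, multiplied by an $H^*(B)$-valued function of moderate growth. It suffices to show, for every $p$, that $e^{u_k/z}\sigma_k|_{t=0}$ has moderate growth on the given ray.

We reduce this to a scalar estimate. The element $\mathbf e$ is a homogeneous non-zero-divisor in $\mathcal H$. For $p'\gg p$, its kernel on $\mathcal H_{p'}$ therefore lies in degrees which vanish in $\mathcal H_p$. So it is enough to estimate $\mathbf e\sigma_k$ in every truncation.

Put $\mathcal Z=(1,\sigma_k)^{\rm tw}$. Then
$$(-z\partial_t)^j\mathcal Z=\big((h\bullet-z\partial_t)^j1,\ \sigma_k\big)^{\rm tw}.$$
By homogeneity, the vectors $(h\bullet-z\partial_t)^j1$, for $0\le j<N$, differ from the basis $h^j$ by a unitriangular polynomial matrix. Thus it is enough to estimate $\mathcal Z$ and its $t$-derivatives.

By unitarity, $(1,L^{\rm tw}x)^{\rm tw}=(J(t,-z),x)^{\rm tw}$. Insert (10), express $\pi_*$ as a residue in $h$, and use
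$$\Gamma(1+w)=w(w-1)\cdots(w-l)\,\Gamma(w-l).$$
The $l$-th summand becomes a residue at $\varsigma=h/z-l$. We obtain
$$\mathcal Z=z^{1-N+c}\,e^{\varepsilon q/z}\,\Phi\big(qz^{-r}e^{-2\pi\sqrt{-1}k};\,v/z,\,\ell/z\big),$$
where
$$\Phi(\zeta;v,\ell)=\frac1{2\pi\sqrt{-1}}\int_{\operatorname{Re}\varsigma=1}\frac{\prod_i\Gamma(\varsigma+v_i)}{\prod_j\Gamma(d_j\varsigma+\ell_j)}\,\zeta^{-\varsigma}\,d\varsigma .$$
This integral converges for $|\arg\zeta|<\pi r/2$ and equals the sum of its residues to the left. Indeed, Gauß' multiplication formula turns it into a Meijer function $G^{N,0}_{N-r,N}$; see [Luk69, section 5.2]. It is holomorphic for small complex $v,\ell$, and nilpotent values are inserted by Taylor expansion.

Put $\upsilon=r(D\zeta)^{1/r}$ and $w=r\varsigma$. By Stirling's formula, the integrand is bounded by
$$C|w|^C\exp\operatorname{Re}\big(w\log(w/\upsilon)-w\big),$$
uniformly for $\operatorname{Re}\varsigma\ge1$ and small $v,\ell$. Move the contour to $\operatorname{Re}w=\operatorname{Re}\upsilon$.

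Along this line, the derivative of the exponent with respect to $\operatorname{Im}w$ is $\arg\upsilon-\arg w$. The exponent therefore attains its maximum, $-\operatorname{Re}\upsilon$, at $w=\upsilon$. For fixed $|\arg\upsilon|<\pi/2$, it decreases at least linearly once $|\operatorname{Im}w|\ge C|\upsilon|$. Hence
$$|\Phi|\le C|\upsilon|^Ce^{-\operatorname{Re}\upsilon}.$$

The same argument applies to the $t$-derivatives, and Cauchy's inequalities give the same bound for the Taylor coefficients in $v,\ell$. At $t=0$ we have $\upsilon=(u_k+\varepsilon)/z$, which proves the proposition. $\square$

## 4.2 The non-ambient part

The subspace $\operatorname{im}i^*$ is invariant under $c_1(X)\circ$. Since this operator is self-adjoint, the orthogonal $\ker i_*$ is invariant as well. The two subspaces need not be complementary, because $E$ need not be ample.

**Lemma 4.2.** *The only possible eigenvalue of $c_1(X)\circ$ on $\ker i_*$ is $-\varepsilon$.*

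*Proof.* Let $\Gamma_l\in\mathrm{CH}_*(X\times_BX)_{\mathbb Q}$ be the push-forward of the virtual class of two-pointed vertical maps of $h$-degree $l$. By the divisor equation,
$$c_1(X)\circ\;=\;c_1(X)\cup\;+\sum_{l>0}rl\,\Gamma_l .$$

We determine the shape of $\Gamma_l$ in the universal family. Let $S$ be the total space of $\pi_*E$, and let $\mathcal X\subset\mathbb P\times_BS$ be the universal zero locus. It is a vector bundle over $\mathbb P$. The localized Euler class of $E_{0,2,l}$ defines a cycle class $\widetilde\Gamma_l$ on $\mathcal X\times_S\mathcal X$, of dimension
$$\dim\mathcal X+rl-1 .$$
Its Gysin pull-back along the section $B\to S$ defining $X$ is $\Gamma_l$.

Each $\mathcal O(d_j)$ separates points in the fibres. Hence, away from the diagonal, $\mathcal X\times_S\mathcal X$ is a vector bundle over the complement of the diagonal in $\mathbb P\times_B\mathbb P$. The localization sequence for Chow groups gives
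$$\widetilde\Gamma_l=\Delta_*(\alpha_l)+e_{\rm loc}(E\boxplus E)\cap\mathrm{pr}^*\Theta_l,\tag{12}$$
with $\alpha_l\in\mathrm{CH}_*(\mathcal X)_{\mathbb Q}$ and $\Theta_l\in\mathrm{CH}_*(\mathbb P\times_B\mathbb P)_{\mathbb Q}$. For dimension reasons, $\alpha_l=0$ unless $r=l=1$. In that case $\alpha_1=\alpha[\mathcal X]$ for some $\alpha\in\mathbb Q$.

After pull-back to $X$, the second term of (12) acts as $i^*\Theta_l\,i_*$. It therefore vanishes on $\ker i_*$. Cup product with $c_1(X)$ is nilpotent, so the lemma follows when $r>1$.

Suppose that $r=1$. The only eigenvalue on $\ker i_*$ is $\alpha$, and we must compute it. Take a fibre $\mathbb P^{N-1}$ of $\pi$ inside the zero section of $\mathcal X\to\mathbb P$. Pull (12) back to it by the Gysin map in the second factor. By (2), the left side becomes the correspondence defining the twisted product. Thus
$$h\bullet x=h\cup x+\alpha x+\Theta(\mathbf ex),\qquad x\in H^*(\mathbb P^{N-1}),$$
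for some linear map $\Theta$. Since $c\ge1$, the class $h^{N-1}$ is an eigenvector with eigenvalue $\alpha$. By (11), either $\alpha=-\varepsilon$, or $\alpha$ is the simple eigenvalue $u_0$.

In the second case, $u_0$ would not occur on the ambient cohomology of a smooth complete intersection of degrees $d_j$ in $\mathbb P^{N-1}$, because $h^{N-1}$ restricts to zero there. Perron's theorem would then give $\nu_0(1)=0$ for that variety. Proposition 4.1, with $B$ a point, gives $\nu_0(1)\ge T>0$. Hence $\alpha=-\varepsilon$. $\square$

## 4.3 The Stokes filtration

**Theorem 4.3.** *The characteristic polynomial of $c_1(X)\circ$ is*
$$(\lambda+\varepsilon)^{\dim H^*(X)-rb}\prod_{k=0}^{r-1}(\lambda-u_k)^b .$$
*For $a>0$,*
$$\mathcal L^\theta_a=\bigoplus_{\substack{|\theta-\theta_k|<\pi/2\\T\cos(\theta-\theta_k)\ge a}}A_k.\tag{13}$$
*For $a\le0$,*
$$\mathcal L^\theta_a=\big\{x:\chi\big(\mathcal L^{\theta-\pi}_{a'},x\big)=0\text{ for all }a'>-a\big\}.\tag{14}$$
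*All these spaces are defined over $\mathbb Q$.*

*Proof.* By Lemma 2.1 and (11), each $u_k$ has multiplicity $b$ on $H^*(\mathbb P)$, and the only other eigenvalue there is $-\varepsilon$. The space $\operatorname{im}i^*$ is a quotient of $H^*(\mathbb P)$, while $H^*(X)/\operatorname{im}i^*$ is dual to $\ker i_*$.

By Lemma 4.2, the eigenvalues on $H^*(X)$ are therefore among $-\varepsilon,u_0,\dots,u_{r-1}$, and each $u_k$ has multiplicity at most $b$. Proposition 4.1 and (9), with $\theta=\theta_k$ and $a=T$, give the opposite inequality.

Proposition 4.1 shows that the right side of (13) is contained in the left side. Its indices are at most $r$ consecutive integers, so the sum is direct. Its dimension is the one prescribed by (9).

If $\nu_{\theta-\pi}(x')+\nu_\theta(x)>0$, then the constant pairing (8) tends to zero, so $\chi(x',x)=0$. This gives one inclusion in (14). Formula (9) and the non-degeneracy of $\chi$ give equality.

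Finally, each $A_k$ is rational and is the sum of its even and odd parts. The form $\chi$ is rational on even cohomology and is $\sqrt{-1}$ times a rational form on odd cohomology. The orthogonals in (14) are therefore rational. $\square$

To interpret this categorically, suppose that no $\cos(\theta-\theta_k)$ vanishes. Put
$$I^+=\{k:|\theta-\theta_k|<\pi/2\},\qquad I^-=\{k:|\theta-\pi-\theta_k|<\pi/2\}.$$
These sets form $r$ consecutive integers, with $I^+$ preceding $I^-$. After mutating the Kuznetsov component into the middle, we have
$$D^b(X)=\Big\langle\big(f^*D^b(B)(k)\big)_{k\in I^+},\ \mathcal K,\ \big(f^*D^b(B)(k)\big)_{k\in I^-}\Big\rangle .$$
Formulas (13) and (14) identify the decaying graded pieces with the first block and the growing pieces with the last block. They identify the piece of rate zero with $K^{\rm top}(\mathcal K)\otimes\mathbb C$. This is assertion 2 of Theorem 1.4.

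It remains to turn on the horizontal curves. Let $\eta$ be an integral ample class on $B$. Let $\star_Q$ be the small quantum product in which a class $\beta$ has weight $Q^{\eta\cdot f_*\beta}$. Each coefficient of $Q$ is a finite sum, as in the proof of Lemma 2.3, and $\star_0=\circ$. If $X$ is Fano, this product is polynomial in $Q$.

Whenever $\star_Q$ converges, define $s_Q(x)$ and $\mathcal L_a^\theta(Q)$ from its standard fundamental solution, as in subsection 4.1.

**Corollary 4.4.** *Suppose that $\star_Q$ converges near $Q=0$. Fix $\theta$, and let $a$ differ from $0$ and from all the numbers $T\cos(\theta-\theta_k)$. Then*
$$\mathcal L^\theta_a(Q)=\mathcal L^\theta_a$$
*for all sufficiently small $Q\ne0$.*

*Proof.* Write $\eta$ also for its pull-back to $X$. The divisor equation gives
$$s_Q(x)=G(Q,z)\,Q^{-\eta/z}s(x),$$
where
$$zQ\partial_QG=G\eta-(\eta\star_Q)G,\qquad G(0,z)=1.\tag{15}$$
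The operator acting on $G$ on the right of (15) has the form $M+O(Q)$, with $M^{p+1}=0$ for some $p$.

For $|z|\le1$, the recursion for the Taylor coefficients of $G$ gives
$$\|G_l\|\le\big(C|z|^{-p-1}\big)^l .$$
Thus $G$ and $G^{-1}$ are bounded on $|Q|=|z|^{p+2}$ as $z\to0$.

Choose a Jordan basis for $M$, with weights between $0$ and $p$ which $M$ raises by one. Rescale the coordinates of weight $j$ by $|Q|^{j/(p+1)}$. In these coordinates, $M+O(Q)$ has norm $O(|Q|^{1/(p+1)})$. The logarithmic derivative of the rescaling is bounded.

Apply Gronwall's inequality along a radius, starting from $|Q|=|z|^{p+2}$. The same reasoning applies to the equation for $G^{-1}$. We obtain
$$\|G^{\pm1}\|\le C|z|^{-C}\exp\big(C|Q|^{1/(p+1)}/|z|\big).$$

The matrices $Q^{\pm\eta/z}$ are polynomial in $z^{-1}$. Hence the exponential rates of $s_Q(x)$ and $s(x)$ differ by at most $C|Q|^{1/(p+1)}$, uniformly in $x\ne0$. For small $Q$, this is less than the distance from $a$ to the finite set of values of $\nu_\theta$. $\square$
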